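\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\eps}{\varepsilon}
\title{Computing the Edit Distance of Random Strings Within a Narrow Band}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Two independent random strings of length $n$ are at edit distance $\Theta(n)$, so algorithms designed for small distances gain nothing on them.

We show that, with probability $1-e^{-\Omega(\sqrt n)}$, all optimal alignments of two such strings stay within $n/2^{(\log n)^c}$ of the main diagonal, where $c>0$ depends only on the alphabet. Hence their edit distance and the length of their longest common subsequence can be computed exactly in one pass, in time $O(n^2/2^{(\log n)^c})$ and space $O(n/2^{(\log n)^c})$.

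The saving exceeds every power of $\log n$. In the worst case such a saving would imply new circuit lower bounds. The main step is a quantitative proof that the limiting mean distance has a strict minimum at equal lengths.
\end{abstract}

\section{Introduction}

The \emph{edit distance} $\Delta(x,y)$ is the least total cost of insertions, deletions and substitutions that turn $x$ into $y$. Insertions and deletions cost $1$. If substitutions also cost $1$ we get the Levenshtein distance. If they cost $2$ we get $|x|+|y|-2\,\mathrm{LCS}(x,y)$. Everything below holds for both choices, over any fixed alphabet of size $q\ge2$.

Exact algorithms for edit distance are fast when an optimal alignment is known to lie near the main diagonal. A band of width $k$ can be searched in one pass, in time $O(nk)$ and space $O(k)$~\cite{Ukk85}. The usual reason to trust a band is a promise that $\Delta(x,y)\le k$, as in the streaming algorithms of Chakraborty, Goldenberg and Kouck\'y~\cite{CGK16}. For $k=o(n)$ almost no pair of strings satisfies this promise. We prove that a narrow band is nevertheless correct on almost all pairs.

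\begin{theorem}\label{thm:main}
There are a constant $c>0$ and a deterministic algorithm that reads $x,y\in\Sigma^n$ once, in parallel from left to right, and uses time $O(n^2/2^{(\log n)^c})$ and space $O(n/2^{(\log n)^c})$. Its output is never smaller than $\Delta(x,y)$, and it equals $\Delta(x,y)$ for all but an $e^{-\Omega(\sqrt n)}$ fraction of the pairs.
\end{theorem}

The algorithm is the banded dynamic program, and our contribution is its analysis. Let $X_a,Y_b$ be independent uniform strings of lengths $a,b$, and put
\[
f(a,b)=\lim_{n\to\infty}\frac{\E\,\Delta(X_{\lfloor an\rfloor},Y_{\lfloor bn\rfloor})}{n},\qquad
\delta(t)=f(1-t,1+t)-f(1,1).
\]
Thus $\delta(t)$ is the penalty, per unit of length, for drifting away from the diagonal at slope $t$. It is convex, even and nonnegative. The difficulty is that it might vanish, or nearly vanish, on an interval around $0$.

\begin{theorem}\label{thm:curve}
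There is a constant $C$ such that $\delta(t)\ge\exp(-(\log(1/t))^C)$ for all sufficiently small $t>0$.
\end{theorem}

We do not reach time $n^{2-\eps}$. Section~\ref{sec:disc} identifies the step where our argument falls short of it.

\subsection{Previous work}

The quadratic dynamic program~\cite{WF74} was improved to $O(n^2/\log^2n)$ on the word RAM by Masek and Paterson~\cite{MP80}. A truly subquadratic worst-case algorithm would refute SETH~\cite{BI15}. Even worst-case time $n^2/\log^{\omega(1)}n$ would show that $\mathsf{NTIME}[2^{O(n)}]$ lacks non-uniform $\mathsf{NC}^1$ circuits~\cite{AHVW16}. Theorem~\ref{thm:main} shows that uniform inputs can be solved faster than this second barrier.

Faster exact algorithms are known for similar strings~\cite{Ukk85,LMS98,CGK16}, and for a random string compared with a noisy copy of itself~\cite{GS20}. See Table~\ref{tab}. The recent approximation schemes~\cite{MR26,Ope26a} apply to all inputs but do not give the exact value.

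\begin{table}[ht]
\centering
\caption{Exact algorithms over a fixed alphabet}\label{tab}
\begin{tabular}{|l|l|l|}\hline
Reference & Inputs & Time\\\hline
\cite{WF74} & all & $O(n^2)$\\\hline
\cite{MP80} & all & $O(n^2/\log^2n)$\\\hline
\cite{Ukk85} & distance at most $k$ & $O(nk)$\\\hline
\cite{LMS98,CGK16} & distance at most $k$ & $O(n+k^2)$\\\hline
\cite{GS20} & random string and noisy copy & $O(n\log n)$\\\hline
This paper & independent random strings & $O(n^2/2^{(\log n)^c})$\\\hline
\end{tabular}
\end{table}

The study of $f$ goes back to Chv\'atal and Sankoff~\cite{CS75}. Houdr\'e and Matzinger~\cite{HM16} confined the slopes of optimal alignments to a fixed interval. They noted that strict concavity of the mean LCS curve would make this interval arbitrarily small. The possibility of a flat piece at the diagonal also complicates the hypotheses of~\cite{AHM12}. Theorem~\ref{thm:curve} rules it out.

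The closest result in method is the recent proof of strict convexity for planar first-passage percolation with exponential weights~\cite{Ope26b}. It too plays a multiscale improvement of local paths under flatness against a lower bound, and it uses spare paths when a construction fails. There the edge weights are independent. In the edit graph one letter affects a whole row, and we also need a rate.

\subsection{Our technique}

A heuristic suggests that most of the fluctuation of $\Delta(X,Y)$ is a function of $X$ plus a function of $Y$. That part is paid by every alignment and has no effect on which one wins. We study the remainder, which we call the \emph{interaction}, and bound it in two ways.

Section~\ref{sec:lower} shows that the interaction has polynomial size. We move $Y$ towards $X$ by carrying out some edits of their optimal alignment. Such a repair may be statistically conspicuous, but in that case its location can be read off from the result. Choosing the location at random then wins back entropy. Repeating this over many scales hides polynomially many repairs at a cost of $O(\log n)$ bits. To locate a repair we use the telescoping of maxima due to Dekking and Host~\cite{DH91}.

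Section~\ref{sec:upper} shows that the interaction is small if $\delta(t)$ is tiny. A long optimal path of slope $t$ is nearly straight at most scales, a principle also used by Mao and Rubinstein~\cite{MR26}. Straight paths have few shapes, so typical strings contain pieces that are just as cheap. This count is in the spirit of Alexander~\cite{Ale97}. Zigzagging along such pieces gives cheap paths between prescribed points, and these stop the interaction from growing.

\section{Preliminaries}

\paragraph{Notations:} Logarithms are natural, $\xi^+=\max(\xi,0)$, and $\|\xi\|_p=(\E|\xi|^p)^{1/p}$. The letter $C$ denotes a constant that may change between occurrences. ``W.h.p.'' means with probability tending to $1$. Symbols introduced in Section~\ref{sec:lower} or~\ref{sec:upper} are local to that section.

\subsection{The edit graph}

The \emph{edit graph} has vertices $(i,j)$. Edges from $(i-1,j)$ and $(i,j-1)$ to $(i,j)$ cost $1$. The \emph{diagonal} edge from $(i-1,j-1)$ costs $0$ if $x_i=y_j$, and the substitution cost otherwise. A path from $u$ to $v$ \emph{covers} one substring of each string. The least cost $\Delta(u,v)$ of such a path is the distance between these substrings.

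On a given path, the \emph{height} of $y_j$ is $i$ if it is inserted along row $i$, and $i-\frac12$ if it is paired with $x_i$. Optimal paths can be uncrossed at common vertices, so one of them maximizes all heights simultaneously. We call it \emph{canonical}. A prefix of a canonical path is canonical for the prefixes it covers.

\subsection{Probabilistic tools}

Put $\gamma=f(1,1)/2$. By subadditivity $f$ is convex and homogeneous. It is also symmetric, so
\begin{equation}\label{eq:mean}
\E\,\Delta(X_a,Y_b)\ge f(a,b)\ge\gamma(a+b).
\end{equation}
We use four known facts.
\begin{enumerate}
\item[(F1)] Suppose a function of $r$ independent letters changes by at most $2$ when one letter changes. Then it deviates from its mean by $h$ or more with probability at most $2e^{-h^2/(2r)}$~\cite{McD89}.
\item[(F2)] $\E\,\Delta(X_n,Y_n)\le2\gamma n+O(\sqrt{n\log n})$~\cite{LMT12}.
\item[(F3)] $\gamma<(q-1)/(q+1)$. Indeed, $\lim\E\,\mathrm{LCS}(X_n,Y_n)/n\ge2q^2/(q^3+2q-1)>2/(q+1)$~\cite{CS75}.
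\item[(F4)] A set of letters \emph{certifies} an event if their values force it. The probability that events $\mathcal A_1,\dots,\mathcal A_\nu$ have pairwise disjoint certificates is at most $\prod_i\Pr[\mathcal A_i]$~\cite{BK85,Rei00}.
\end{enumerate}
Integrating (F4) over thresholds gives its functional form~\cite{GR07}. For nonnegative variables $g_i$, consider the largest product $\prod a_i$ such that the events $\{g_i\ge a_i\}$ have disjoint certificates. Its expectation is at most $\prod\E g_i$.

\section{Towards a Narrow Band: the Interaction is Large}\label{sec:lower}

\begin{proposition}\label{prop:lower}
There are constants $K,p_0,\chi_0>0$ such that the following holds for $n=AK^A$ and all large integers $A$. For every $\alpha:\Sigma^*\to\mathbb R$ there is $n'$ with $|n'-n|\le\sqrt n$ and
\[
\|\Delta(X_n,Y_{n'})-\alpha(X_n)-\alpha(Y_{n'})\|_{p_0}\ge n^{\chi_0}.
\]
\end{proposition}

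Throughout this section $K$ is a large integer depending on $q$, and $A\to\infty$.

\subsection{Repairing blocks}

Let $X,Y$ be uniform of length $n$, and cut $X$ into $m=K^A$ \emph{blocks} of length $A$. Cut the canonical path at its first visits to rows $A,2A,\dots,n-A$. This gives \emph{pieces} $Z=(Z_1,\dots,Z_m)$. We record each piece as a sequence of steps together with the letters they cover.

The \emph{core} of a piece runs from its first to its last diagonal edge, inclusive. Let the core of $Z_i$ cover $u_i$ in $X$ and $v_i$ in $Y$. To \emph{repair} block $i$, replace $v_i$ by $u_i$ and replace the core by diagonal edges. Repairing a set $S$ of blocks gives $Y^S$ and $Z^S$.

\begin{lemma}\label{lem:repair}
$Z^S$ is the canonical path of $(X,Y^S)$, and $\Delta(X,Y^S)=\Delta(X,Y)-\sum_{i\in S}\Delta(u_i,v_i)$.
\end{lemma}
\begin{proof}
The repair carries out the edits of the cores, of total cost $D=\sum_S\Delta(u_i,v_i)$. Call a letter of $Y^S$ \emph{old} unless one of these edits inserted it. Undoing the edits turns any path $Q$ for $(X,Y^S)$ into a path for $(X,Y)$ of cost at most $\cost(Q)+D$, with old letters at the same heights. Hence $Z^S$ is optimal.

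If $Q$ is canonical, the resulting path is optimal. So no old letter is higher in $Q$ than in $Z^S$, and the two paths agree on old letters. Between consecutive old letters of a repaired core, $Z^S$ has cost $0$. The same must hold for $Q$, so $Q=Z^S$.
\end{proof}

Call block $i$ \emph{eligible} if $Z_i$ covers at most $qA$ letters of $Y$, has a core, and satisfies $\Delta(u_i,v_i)\ge\big||u_i|-|v_i|\big|+\eps_0A$.

\begin{lemma}\label{lem:eligible}
For a small enough constant $\eps_0>0$, w.h.p.\ all but $o(m)$ blocks are eligible.
\end{lemma}
\begin{proof}
Put $\gamma_1=(q-1)/(q+1)$ and $\eps_1=(\gamma_1-\gamma)/4$, which is positive by (F3). Call a pair $(x,y)$ with $|x|=A$ and $|y|\le qA$ \emph{unusual} if one of the following holds.
\begin{itemize}
\item $\Delta(x,y)<\gamma(|x|+|y|)-A^{3/4}$.
\item Some substrings of $x$ and $y$, of lengths $a\le b$ in either order, have $a>b/q+\eps_1A$ and LCS at least $a-\eps_0A$.
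\end{itemize}
A fixed string of length $a'$ is a subsequence of a uniform string of length $b$ with probability $\Pr[\mathrm{Bin}(b,1/q)\ge a']$. A union bound over the substrings and the omitted letters shows that the second case has probability $e^{-\Omega(A)}$ for small $\eps_0$. By (F1), the first has probability $e^{-\Omega(\sqrt A)}$. There are at most $(e(A+1))^m$ ways to cut $Y$ into $m$ parts, and each gives independent pairs. So w.h.p.\ at most $mA^{-1/4}$ pieces cover unusual pairs.

Let a piece that is not unusual cover $r$ letters in total. Its cost is at least $\gamma r-A^{3/4}$. If it is ineligible, its cost is at least $\gamma_1r-2\eps_1A\ge\gamma r+2\eps_1A$. This is clear if the piece is too long or has no core. Otherwise the core strings have lengths $a\le b$ and LCS at least $a-\eps_0A$. Then $a\le b/q+\eps_1A$, so $b-a\ge\gamma_1(a+b)-2\eps_1A$, while letters outside the core cost $1$ each. The total cost is $2\gamma n+o(n)$ w.h.p., and the lemma follows.
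\end{proof}

\subsection{Hiding the repairs}

For a sequence $z$ of pieces, let $|z|$ be the number of letters of the second string that it covers. Let $\mu(z)$ be the probability, given $X$, that $Z$ begins with $z$. Call $z$ \emph{possible} if $\mu(z)>0$, and put
\[
\varphi(z)=\log(\mu(z)q^{|z|})\le0.
\]
Given $X$, a possible sequence of $t$ pieces is determined by the letters it covers. Therefore $\E e^{-\varphi(Z_{\le t})}\le n+1$, and $\E\varphi(Z_{\le t})\ge-\log(n+1)$.

Arrange the blocks in a $K$-ary tree. A \emph{window} of level $j$ consists of $K^j$ consecutive blocks. Write $Z_{\le W}$ for the pieces up to the end of window $W$, and put $\tp_W(z)=\max_{t\in W}\varphi(z_{\le t})$. Probabilities at a given level always include a uniform choice of the window.

Let $b_j=\E[\tp_W(Z)-\tp_{W'}(Z)]\ge0$, where $W$ has level $j$ and $W'$ is a random child. The sum of the $b_j$ telescopes and is at most $\log(n+1)\le2A\log K$. Call level $j$ \emph{calm} if $b_j\le K^2$. At most $A/K$ levels are not calm.

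A \emph{rule} for $W$ is a randomized procedure that reads $X$ and $Z_{\le W}$. It outputs a set $S\subseteq W$ of eligible blocks and a \emph{price} $c\ge0$. We require, for every $X$ and every sequence $y$ of pieces,
\begin{equation}\label{eq:rule}
\sum_{z\text{ possible}}q^{-|z|}\;\E\big[e^{-c}\,\mathbf 1\{z^S=y\}\ \big|\ Z_{\le W}=z\big]\le q^{-|y|}.
\end{equation}
So the price bounds how much the repair can concentrate the uniform measure.

At level $0$, output the block if it is eligible and $\emptyset$ otherwise, at price $c_0=(q+3)A\log q$. This satisfies~\eqref{eq:rule}. Indeed, the eligible last pieces have total weight $\sum q^{-|z_i|}\le qA+1$, and a repaired piece covers at most $(q+1)A$ letters of the second string.

Given rules for the children $W_1,\dots,W_K$ of $W$, pick distinct $i,i'$ uniformly at random. Run their rules with independent coins, obtaining $(S_i,c_i)$ and $(S_{i'},c_{i'})$. Put $\Lambda=\log(K/4)$ and $M=3K^4+\Lambda$.

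\begin{lemma}\label{lem:step}
There is an event $\mathcal G$, determined by $X,Z_{\le W},i,S_i$, for which the following is a rule for $W$, whether or not merging is allowed.
\begin{enumerate}
\item If merging is allowed and $c_i,c_{i'}\le M$, output $S_i\cup S_{i'}$ at price $c_i+c_{i'}+2$.
\item If $c_i>M$ and $\mathcal G$ holds, output $S_i$ at price $c_i-\Lambda+2$.
\item In all other cases output $S_i$ at price $c_i+2$.
\end{enumerate}
At a calm level, $\Pr[\mathcal G]\ge1-5/K$.
\end{lemma}
\begin{proof}
For $h<K$, let $\nu_h$ be the law of $(Z^{S_h})_{\le W_{h+1}}$ given $X$. Let $\rho_h(y)$ be the ratio $\nu_h/\mu$ evaluated at $y_{\le W_{h+1}}$, with $0/0=0$. Define
\[
h_1=\min\{h:\rho_h(y)>K^2\},\qquad h_2=\min\{h:\tp_{W_h}(y)>\tp_{W_1}(y)+K^4\}.
\]
Let $\mathcal L(y)=\{h_1,h_1+1,h_2-1,h_2\}$, omitting undefined entries. Now take $y=(Z^{S_i})_{\le W}$, and let $y',z'$ be the prefixes of $y,Z$ up to the end of $W_{i+1}$. Put $\iota=\log(\nu_i(y')q^{|y'|})-\varphi(z')$. Let $\mathcal G$ be the event that $i<K$ and either $\iota\le3K^4$ or $i\in\mathcal L(y)$.

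We check~\eqref{eq:rule}, ignoring the additive $2$ at first. Case 3 contributes at most $q^{-|y|}$, by averaging~\eqref{eq:rule} over the children. So does Case 1: apply~\eqref{eq:rule} to the later child and then to the earlier one. Case 2 with $i\in\mathcal L(y)$ contributes at most $(4/K)e^\Lambda q^{-|y|}=q^{-|y|}$. In the rest of Case 2 the price is at least $\iota$. For each $i$, the definition of $\nu_i$ gives
\[
\sum_zq^{-|z|}\Pr[z^{S_i}=y\mid z]\,\frac{\mu(z')q^{|z'|}}{\nu_i(y')q^{|y'|}}\le q^{-|y|}.
\]
There are four contributions and $4e^{-2}<1$, so~\eqref{eq:rule} holds.

At a calm level, discard the following events.
\begin{itemize}
\item $i\in\{1,K\}$. This has probability $2/K$.
\item Some $\rho_h(Z)$ exceeds $K^2$. By Markov's inequality this has probability at most $1/K$.
\item Some child has $\tp_{W_h}(Z)<\tp_W(Z)-K^4$. By calmness this has probability at most $1/K$.
\item The process $R_t=\exp(\varphi(y_{\le t})-\varphi(Z_{\le t}))$ is at most $e^{2K^4}$ somewhere in $W_{i+1}$, but at least $Ke^{2K^4}$ at its end. After $W_i$ the same pieces are appended to $y$ and $Z$, so $R_t$ is a nonnegative supermartingale. By optional stopping this event has probability at most $1/K$.
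\end{itemize}
Suppose none of them occurs and $\iota>3K^4$. The sequences $y$ and $Z$ agree before $W_i$. So if $\rho_i(y)>K^2$, then $h_1\in\{i-1,i\}$. Otherwise the last value of $\log R_t$ in $W_{i+1}$ is $\iota-\log\rho_i(y)\ge2K^4+\log K$. Then $\log R_t>2K^4$ throughout $W_{i+1}$, which gives $h_2\in\{i,i+1\}$. In both cases $i\in\mathcal L(y)$.
\end{proof}

Fix a small constant $\eps_2\in(0,1/4)$ and put
\[
A_2=\lfloor\eps_2A\rfloor,\qquad N=K^{A_2},\qquad\kappa=1/(4M),\qquad r_0=2^{\kappa A_2/2-1}=n^{\Omega(1)}.
\]

\begin{lemma}\label{lem:many}
There is a level $j_1\in[A/2,3A/4]$ such that, if merging is allowed exactly at the levels above $j_1$, the rule at level $j_1+A_2$ has $\Pr[|S|\ge r_0]\ge\kappa/2$. Its price is always $O(\log n)$.
\end{lemma}
\begin{proof}
A level raises the price by at most $M+2$, which proves the last claim.

First forbid merging everywhere, and let $c^{(j)}$ be the price at level $j$. Prices are nonnegative, so summing Lemma~\ref{lem:step} over the levels gives
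\[
\sum_{j<A}\Pr[c^{(j)}>M]\le\frac{c_0+2A}{\Lambda}+\frac{6A}{K}\le\frac A{1000}.
\]
Hence we can choose $j_1\in[A/2,3A/4]$ so that $\Pr[c^{(j_1)}>M]\le1/20$, and at most $10A_2/K$ of the next $A_2$ levels are not calm.

At level $j_1$ the rule picks a uniform block. Give it weight $1$ if it is eligible and the price is at most $M$, and weight $0$ otherwise. Each merge halves all weights. Let $\omega\le1$ be the total weight of the output, and let $D=\sum w\log_2(1/w)$, summed over its weights.

Merging is symmetric in $i,i'$. So $\E\omega$ is the same at all these levels, and it is at least $9/10$ by Lemma~\ref{lem:eligible}. For the same reason a level increases $\E D$ by $g=\E[\omega_i\mathbf 1_{\rm merge}]$, and it changes $\E[\omega c]$ by at most
\[
2+Mg-\Lambda\,\E\big[\omega_i\mathbf 1\{c_i>M\}\mathbf 1_{\mathcal G}\big].
\]
If $g<1/10$, then $\Pr[\text{merge}]\le1/5$ and so $\Pr[c_i>M]\ge2/5$. At a calm level the last expectation is then at least $1/4$. In all cases, the change at a calm level is at most $2+Mg-\frac\Lambda4(1-10g)$.

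The quantity $\E[\omega c]$ starts at most $M$ and stays nonnegative. Summing over the levels gives $\E D\ge\kappa A_2$ at the end. Finally $D\le A_2$, and $D\le1+\log_2|S|$ when $S\ne\emptyset$. The lemma follows.
\end{proof}

\subsection{The repairs do not help a fresh string}

Let $\Phi(y)=\E\,\Delta(X_n,y)$. The window in Lemma~\ref{lem:many} has $N$ subwindows of $b=K^{j_1}$ blocks each. The output $S$ is a subset of $N$ \emph{candidates}, one uniform block from each subwindow. The candidates are independent of each other and of $X,Y$.

\begin{lemma}\label{lem:fresh}
If $\eps_2$ is small enough, then w.h.p.\ every set $S$ of at least $r_0$ eligible candidates satisfies
\[
\Phi(Y)-\Phi(Y^S)\le\sum_{i\in S}\Delta(u_i,v_i)-\eps_0A|S|/3.
\]
\end{lemma}
\begin{proof}
Replace each $v_i$, $i\in S$, by a fresh uniform string of length $|v_i|$, and let $\Phi^0$ be the resulting mean of $\Phi$. Define $\Phi^1$ in the same way with lengths $|u_i|$. Then $|\Phi^0-\Phi^1|\le\sum_S\big||u_i|-|v_i|\big|$. By eligibility, it suffices to exclude two kinds of violation:
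\[
\text{(i)}\ \ \Phi(Y)-\Phi^0>\eps_0A|S|/3,\qquad\text{(ii)}\ \ \Phi^1-\Phi(Y^S)>\eps_0A|S|/3.
\]
Fix the positions of $r$ pairs $u_i,v_i$. By (F1), each violation has probability at most $e^{-c_1Ar}$ for a constant $c_1\in(0,1)$. For (ii) this holds conditionally on $Y$. Choose $\eps_2$ so that $N^4\le e^{c_1A}$. Except with probability $1/N$, the random window covers at most $N^2bA$ letters of $Y$. We count only such cases.

For (i), there are at most $n(qN^2bA^2)^r$ families of $r$ intervals of $Y$. Given $X,Y$ and the window, a fixed family comes from candidates with probability at most $b^{-r}$. The union bound is at most $\sum_{r\ge r_0}n2^{-r}=o(1)$.

For (ii), fix $Y$, the window and the candidates. Shift all candidates cyclically within their subwindows, obtaining $b$ disjoint tuples. Suppose more than $b/r_0$ tuples contain violating sets. One set from each gives $r\ge b$ blocks in total. These blocks and the positions of their $u_i,v_i$ can be specified in at most
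\[
\binom{Nb}{r}A^{2r}\cdot n\binom{N^2bA}{r}(qA)^r\le n(CN^3A^4)^r
\]
ways, since the intervals appear in the same order in both strings. For a fixed specification the violations depend on disjoint letters of $X$. So they all occur with probability at most $e^{-c_1Ar}$, and the union bound is again $o(1)$. All shifts have the same distribution. Hence the actual tuple contains a violation with probability at most $1/r_0+o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Put $F(x,y)=\Delta(x,y)-\alpha(x)-\alpha(y)$ and $\tilde F(x,y)=F(x,y)-\E F(X_n,y)$. By Lemmas~\ref{lem:repair}, \ref{lem:many} and~\ref{lem:fresh}, with probability at least $\kappa/4$,
\[
\tilde F(X,Y)-\tilde F(X,Y^S)=\sum_{i\in S}\Delta(u_i,v_i)-\Phi(Y)+\Phi(Y^S)\ge2r_0.
\]
The length of $Y^S$ differs from $n$ by at most $qAN\le\sqrt n$. By Lemma~\ref{lem:repair}, the pair $(X,Y^S)$ determines $Z^S$. So~\eqref{eq:rule} and the price bound give $\Pr[Y^S=y\mid X]\le n^Cq^{-|y|}$.

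It follows that $\Pr[|\tilde F(X_n,Y_{n'})|\ge r_0]\ge n^{-C}$ for some $n'$ in the stated range. For this $n'$ we have $2\|F\|_p\ge\|\tilde F\|_p\ge r_0n^{-C/p}$. A large constant $p$ finishes the proof.
\end{proof}

\section{A Flat Mean Curve Makes the Interaction Small}\label{sec:upper}

\begin{proposition}\label{prop:upper}
Fix $\chi\in(0,1/10)$ and $p\ge4/\chi$. Put $c=\chi^2/20000$ and $t=2^{-\lfloor(\log n)^c\rfloor}$. If $\delta(t)\le n^{-2}$, then there is $\alpha:\Sigma^*\to\mathbb R$ such that, whenever $|n'-n|\le\sqrt n$,
\[
\|\Delta(X_n,Y_{n'})-\alpha(X_n)-\alpha(Y_{n'})\|_p\le n^{\chi+o(1)}.
\]
\end{proposition}

In this section $X,Y$ are doubly infinite, $n$ is large, and constants may depend on $q,\chi,p$. We describe the vertex $(i,j)$ by its \emph{time} $\tau=(i+j)/2$ and \emph{offset} $d=(j-i)/2$. The law of the edit graph is invariant under translations and under the mirror map $d\mapsto-d$.

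\subsection{Choosing the scales}\label{sec:scales}

Let $\Gamma$ be an optimal path from the origin to $(\tau,d)=(T,tT)$, where $T\to\infty$ with $n$ fixed. W.h.p.\ its cost is $(2\gamma+\delta(t)+o(1))T$.

For \emph{levels} $j=1,\dots,J=\lceil\log_2n\rceil$, put $w_j=2^j$. The path completes a \emph{$j$-crossing} each time its offset has moved by $w_j$ since the previous $j$-crossing, or since the start. Let $\sigma_jT/w_j$ be the number of $j$-crossings. The $\sigma_j$ are nonincreasing and lie in $[t/2,1]$. Let $s_j$ be the power of two in $(\sigma_j/400,\sigma_j/200]$, and put $\ell_j=w_j/s_j$.

A \emph{run} is a maximal interval of levels with a common value $s_j=s$. There are $O(\log(1/t))$ runs. For a run starting at level $j_0$, define the \emph{clock} at a vertex of $\Gamma$ as
\[
s\tau+w_{j_0}\cdot(\text{number of $j_0$-crossings so far}).
\]
For $k$ in the run, cut $\Gamma$ where the clock first reaches each multiple of $w_k$. Call the parts \emph{$k$-steps}. We discard the bounded final part after the last multiple of $w_J$. A $k$-step has duration at most $3\ell_k$, and its offsets vary by at most $5w_k$. There are between $200T/\ell_k$ and $402T/\ell_k$ such steps.

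The \emph{velocity} of a $k$-step with displacement $(\tau,d)$ is $(\tau/\ell_k,d/w_k)$. It is the average of the velocities of its two halves. Let $Q_k\le34$ be the mean squared velocity of the $k$-steps. For $k<k'$ in a run, $Q_k-Q_{k'}$ is the mean squared difference between the velocity of a $k$-step and that of the $k'$-step containing it.

Split the levels into \emph{epochs} of $\lfloor(\log n)^{1/4}\rfloor$ levels. An epoch is \emph{straight} if it lies in one run and $Q$ drops by at most $\zeta=(\log n)^{-1/2}$ across it. The other epochs contain $O((\log n)^{3/4+c})$ levels in total.

The sequence $(s_j)$ and the set of straight epochs take finitely many values. Fix values that occur with probability bounded away from $0$ for infinitely many $T$. From now on these values are deterministic.

\subsection{The function $\alpha$ and crude bounds}

For $|x|=\ell$, let $j$ be the least level with $\ell\le\ell_j$, or $j=J$ if there is none. Align $x$ with a fresh $Y_\ell$ by the cheapest path with offsets in $[-2w_j,2w_j]$. Define $\alpha(x)$ as the expected cost minus $\gamma\ell$. The function $\alpha$ is subadditive under concatenation, and so is
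\[
D(\ell)=\E\alpha(X_\ell)-\gamma\ell\ge0.
\]
We call $\alpha(x')+\alpha(x'')-\alpha(x'x'')$ the \emph{defect} of the cut $x'|x''$. For a path $P$ from $u$ to $v$, let $\alpha(P)=\alpha(u,v)$ be the sum of $\alpha$ over the two covered substrings. We extend other functions of strings to paths in the same way.

A \emph{$j$-link} is a pair $u,v$ with $v-u=(\tau,d)$, $\ell_j\le\tau\le2\ell_j$ and $|d|\le w_j$. It is \emph{slow} if $|d|\le w_j/2$. We traverse it by the cheapest path whose offset stays within $2w_j$ of that of $u$. Let $e_j(u,v)$ be the cost of this path minus $\alpha(u,v)$. A vector with $\tau\ge\ell_j$ and $|d|\le w_j\lfloor\tau/\ell_j\rfloor$ \emph{splits} into $j$-links that follow its segment. With half this bound on $|d|$, it splits into slow links.

A \emph{$j$-cell} is a box of the lattice $\ell_j\mathbb Z\times w_j\mathbb Z$. For a cell, let $R_j$ be the maximum of the following quantities:
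\begin{itemize}
\item $e_j(u,v)^+$, over slow links starting in the cell;
\item the defects of substrings of $X$ or $Y$ of length at most $\ell_j$, cut at a vertex of the cell.
\end{itemize}
Our goal is to bound the growth of
\[
H_j=1+\max_{\ell\le\ell_j}D(\ell)+\|R_j\|_p+\max_{\text{links }(0,v)}\|e_j(0,v)^+\|_p,\qquad U_k=\max_{j\le k}2^{\chi(k-j)}H_j.
\]

Let $\alpha_j(x)\ge\alpha(x)$ be the least sum of $\alpha$ over factorizations of $x$ into parts of length at most $\ell_j$. Cutting one part of an optimal factorization shows that
\begin{equation}\label{eq:quasi}
0\le\alpha_j(x')+\alpha_j(x'')-\alpha_j(x'x'')\le R_j,
\end{equation}
where $R_j$ belongs to the cell of the cut. Also $\gamma\ell\le\E\alpha_j(X_\ell)\le\gamma\ell+(\ell/\ell_j+1)H_j$. By~\eqref{eq:quasi}, a chain of $j$-links from $u$ to $v$ has cost at most
\begin{equation}\label{eq:chain}
\alpha_j(u,v)+\sum_{\text{links}}e_j^++2\sum_{\text{cuts}}R_j.
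\end{equation}

\begin{lemma}\label{lem:save}
Let $m\ge1$, and let $G$ be the maximum of $\alpha_j(P)-\cost(P)$ over paths in a box of duration $m\ell_j$ and width $mw_j$. Then $\|G\|_r\le Crm^2H_j$ for all $r\ge1$. In particular $\|e_j(0,v)\|_p\le CH_j$ for every link.
\end{lemma}
\begin{proof}
Fix vertices $u$ before the box and $v$ after it, each joined to all vertices of the box by $O(m)$ slow links. Route a path from $u$ to $v$ through a maximizer. By~\eqref{eq:quasi} and~\eqref{eq:chain}, $\Delta(u,v)\le\alpha_j(u,v)-G+C\sum R_j$, where the sum is over $O(m^2)$ fixed cells. Taking expectations and using~\eqref{eq:mean} gives $\E G\le Cm^2H_j$.

The quantity $\alpha_j(P)-\cost(P)$ is subadditive, is at most $4$ on an edge, and depends only on the letters covered by $P$. Put $x=2\E G+1$. If $G\ge i(x+4)$, greedy cutting gives $i$ disjoint certificates for $\{G\ge x\}$. By (F4) this has probability at most $2^{-i}$.
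\end{proof}

Apply this to a box around the diagonal and average over $Y$. For all substrings $x$ of $X$ whose defining paths lie in the box, we get
\begin{equation}\label{eq:hull}
0\le\alpha_j(x)-\alpha(x)\le\E[G\mid X].
\end{equation}
The same holds with $X$ and $Y$ exchanged.

\begin{lemma}\label{lem:crude}
Let $j<k$ and $m=\ell_k/\ell_j$. Let $\Xi$ be $R_k$, or $e_k(0,v)^+$ for a fixed link. For every event $\mathcal A$,
\[
\|\Xi\mathbf 1_{\mathcal A}\|_p\le Cm^{2/p}H_j+Cm^CH_j\Pr[\mathcal A]^{1/(2p)}.
\]
In particular $H_k\le Cm^CH_j$.
\end{lemma}
\begin{proof}
By~\eqref{eq:hull}, replacing $\alpha$ by $\alpha_j$ in $\Xi$ causes an error of $2p$-norm at most $Cm^2H_j$. Split $k$-links into $j$-links, slow ones into slow ones. Up to this error, \eqref{eq:quasi} and~\eqref{eq:chain} bound $\Xi$ by a sum of $O(m)$ terms. They come from a fixed family of $O(m^2)$ nonnegative variables of $p$-norm at most $H_j$.

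The terms lie along a chain of slope at most $1/200$. So each depends on letters disjoint from those of all but $O(1)$ others. Compare every term with the largest one. The sum is at most
\[
C\max\xi+Cm\max\min(\xi,\xi'),
\]
where the maxima range over the family and over its independent pairs. The first maximum has $p$-norm at most $Cm^{2/p}H_j$. For the second, use $\|\min(\xi,\xi')\|_{2p}\le\|\sqrt{\xi\xi'}\|_{2p}\le H_j$ and H\"older's inequality. The bound on $H_k$ also uses the subadditivity of $D$.
\end{proof}

\subsection{Cheap paths at straight scales}

Let $M$ be the largest power of $4$ not exceeding $(\log n)^{\chi/2000}$. Put
\[
m=M^{\lceil2/\chi\rceil},\qquad L=m^{64},\qquad\eps=M^{-\chi/2}.
\]
Then $\zeta m^2L^4\le1$. A level is \emph{inner} if it lies in a straight epoch, at least $\log_2\log n$ levels from both ends.

\begin{lemma}\label{lem:cheap}
Let $k$ be inner and $h=k-\log_2M$. Suppose $v=(\tau,d)$ splits into $h$-links and $\ell_k/\sqrt M\le\tau\le2\ell_k$. Then the cheapest path from $0$ to $v$ within offset $Cw_h$ of the segment has expected cost at most $2\gamma\tau+C\eps U_k$.
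\end{lemma}
\begin{proof}
Put $j=h-\log_2m$, $H=H_j$ and $s=s_k$. Let $\gamma'=\lim\E\alpha_j(X_\ell)/\ell$, so that $\gamma\le\gamma'\le\gamma+H/\ell_j$. Define
\[
\beta(x)=\alpha_j(x)-(\gamma'-\gamma)|x|.
\]
This function also satisfies~\eqref{eq:quasi}. The sequence $\E\alpha_j(X_\ell)-H$ is superadditive, so $\gamma\ell\le\E\beta(X_\ell)\le\gamma\ell+H$. Call $\beta(P)-\cost(P)$ the \emph{saving} of $P$.

\emph{Types.} Two points are \emph{near} if they differ by at most $3\ell_j$ in time and $3w_j$ in offset. A \emph{type} is a vector $a\in\ell_j\mathbb Z\times w_j\mathbb Z$ with coordinates bounded by $10\ell_h$ and $10w_h$. Let $Z_a$ be the largest saving of a path from near $0$ to near $a$ inside the box $[-20\ell_h,20\ell_h]\times[-20w_h,20w_h]$. It is $-\infty$ if there is no such path. Lemma~\ref{lem:save} gives $\|Z_a^+\|_r\le Crm^2H$. Put
\[
\lambda=\frac1{H\sqrt L},\qquad\Theta=m^8H,\qquad\bar Z_a=\max(Z_a,-\Theta),\qquad\psi(a)=\frac1\lambda\log\E e^{\lambda Z_a}.
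\]
From $e^x\le1+x+x^2e^{|x|}$ we get
\begin{equation}\label{eq:psi}
\psi(a)\le\E\bar Z_a+C\lambda\Theta^2\le\E\bar Z_a+H.
\end{equation}
Consequently $\psi(a)\ge-CH$ implies $\Pr[Z_a<-\Theta]=O(m^{-6})$.

\emph{Building paths from types.} A \emph{stage} of type $a$ has displacement $a+(18\ell_j,0)$. It consists of a path attaining the copy of $Z_a$ translated by $(9\ell_j,0)$, joined to the two ends by $O(1)$ slow $j$-links. Mirror types have the same law.

Suppose a vector $v$ of duration $\tau$ splits into $j$-links. Suppose also that it is the sum of $1\le r=O(M)$ stages, with types satisfying $\psi(a_i)\ge-CH$, and possibly a remainder of $O(1)$ $h$-links. We claim that some random path from $0$ to $v$ has expected cost at most
\begin{equation}\label{eq:build}
2\gamma\tau-\sum_i\E\bar Z_{a_i}+CrH+CH_h,
\end{equation}
where the last term is absent if there is no remainder.

Let $v'$ be the end of the stages, and let $B$ be the cost of the remainder. If all the translated variables $Z_{a_i}$ are at least $-\Theta$, use the stages and the remainder. By~\eqref{eq:quasi} the cost is at most
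\[
\beta(0,v')-\sum_i\bar Z_{a_i}+\Omega+B,\qquad\Omega\ge0,\quad\E\Omega\le CrH.
\]
Otherwise use $j$-links all the way. By~\eqref{eq:chain}, and Lemma~\ref{lem:save} applied to the remainder, the same bound holds with an extra term of $2$-norm $O(rm^2H)$. This case has probability $O(Mm^{-6})$. By Cauchy--Schwarz, the extra term contributes $O(rH)$ to the expectation. This proves~\eqref{eq:build}.

If $\psi(a)\ge0$, apply~\eqref{eq:build} to $a$ followed by its mirror, and compare with~\eqref{eq:mean}. Together with~\eqref{eq:psi}, this gives
\begin{equation}\label{eq:all}
\psi(a)\le CH\quad\text{for every type }a.
\end{equation}

\emph{The types along $\Gamma$.} Let $\nu$ be the number of $h$-steps of $\Gamma$, and collect them into consecutive groups of $L$. A group is \emph{regular} if all its step endpoints are within $(\ell_j,w_j)$ of the equally spaced points on its chord. In an irregular group, some step has velocity at distance at least $1/(mL)$ from that of the group. So the fraction of irregular groups is at most $\zeta m^2L^3\le1/L$.

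Assign to each step endpoint a nearby lattice point. At group ends and inside irregular groups, take the corner of its $j$-cell. Inside a regular group, interpolate between the points assigned to its ends and round to the lattice. The differences of consecutive lattice points form a sequence of types $a_1,\dots,a_\nu$. At most $\exp(C\nu(\log L)/L)$ sequences can arise.

By (F1), w.h.p.\ $\beta(\Gamma)\ge2\gamma T-o(T)$. By subadditivity, the savings of the steps then sum to at least $-(\delta(t)+o(1))T\ge-\nu$. This is our only use of the hypothesis on $\delta$.

Different steps cover disjoint letters. Fix a sequence with $\sum\psi(a_i)\le-2\nu H$. By the functional form of (F4) and Markov's inequality, it is realized with total saving at least $-\nu$ with probability at most $e^{-\lambda\nu H}=e^{-\nu/\sqrt L}$. The union bound tends to $0$ as $T\to\infty$. So some realization of $\Gamma$ with our fixed scales has $\sum\psi(a_i)\ge-2\nu H$. By~\eqref{eq:all}, any constant fraction of its steps contains one with $\psi(a_i)\ge-CH$.

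\emph{A steep type and a long type.} Let $(\tau_i,d_i)$ be the displacements of the steps. Each $(h+5)$-crossing contributes at least $32w_h-10w_h$ to $\sum|d_i|$. Since $\sigma_{h+5}\ge200s$, we get $\sum|d_i|\ge130sT$. Hence
\[
\sum_i(|d_i|-30s\tau_i)\ge100sT\ge\nu w_h/5.
\]
Each term is at most $5w_h$. So a constant fraction of the steps are \emph{steep}, meaning $|d_i|\ge30s\tau_i+w_h/10$. Likewise $\sum\tau_i\ge\nu\ell_h/403$, so a constant fraction are \emph{long}, meaning $\tau_i\ge\ell_h/1000$. Choose one step of each kind with $\psi\ge-CH$.

Concatenate $10^4$ stages of the steep type, one stage of the long type, and one of its mirror. Up to mirroring, the displacement $(\tau_*,d_*)$ satisfies
\[
\ell_h/C_1\le\tau_*\le C_1\ell_h,\qquad10s\tau_*\le d_*\le C_1w_h
\]
for a constant $C_1$. The line from $0$ through $v-(6C_1\ell_h,0)$ has slope at most $2s$ in absolute value. Follow it by moves $(\tau_*,\pm d_*)$, always choosing the sign towards the line, until the time reaches $\tau-6C_1\ell_h$. This takes $O(M)$ stages and stays within $2C_1w_h$ of the line. What is left splits into $O(1)$ $h$-links.

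Both paths used in~\eqref{eq:build} stay within $O(w_h)$ of the segment. By~\eqref{eq:psi} and~\eqref{eq:build}, the expected cost exceeds $2\gamma\tau$ by at most
\[
C(MH_j+H_h)\le C\big(M(Mm)^{-\chi}+M^{-\chi}\big)U_k\le C\eps U_k.\qedhere
\]
\end{proof}

\subsection{Bounding the growth}

We record two consequences. First, at an inner level $k$,
\begin{equation}\label{eq:D}
D(\ell)\le C\eps U_k\qquad\text{for }\ell=O(\ell_k).
\end{equation}
For $\ell\le\ell_k/\sqrt M$ this follows from the definition of $U_k$. For larger $\ell$ it follows from Lemma~\ref{lem:cheap} and subadditivity. So any fixed defect at this scale has mean $O(\eps U_k)$.

Second, suppose two random paths between the same fixed vertices both have expected cost at most $2\gamma\tau+\eta$. Both cost at least $\Delta$, whose mean is at least $2\gamma\tau$. Hence
\begin{equation}\label{eq:compare}
\text{their costs differ by at most $2\eta$ in $1$-norm.}
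\end{equation}

Define the interaction at level $k$ and its size by
\[
I_k=e_k\big(0,(\ell_k,0)\big)+D(\ell_k),\qquad V_k=\|I_k\|_2.
\]
The definition of $\alpha$ gives $\E[I_k\mid X]=\E[I_k\mid Y]=0$. Lemma~\ref{lem:save} gives $\|I_k\|_4\le CH_k$.

\begin{lemma}\label{lem:dich}
There are constants $a,C_*$ such that every inner level $k$ has $U_k=2^\chi U_{k-1}$ or $U_k\le C_*V_{k-a}$.
\end{lemma}
\begin{proof}
Put $g=k-a$. Constants written $C$ do not depend on $a$. For $v$ as in Lemma~\ref{lem:cheap}, let $\xi_v$ be the cost of the path given there minus $\alpha(0,v)$.

Follow $v$ by its mirror, reaching $(2\tau,0)$. Compare this route with the chain of $g$-links of offset $0$, all of duration $\ell_g$ except possibly the last. By~\eqref{eq:D} and~\eqref{eq:compare}, the sum of $\xi_v$ and an independent copy has $1$-norm at most $C2^a(V_g+\eps U_k)+CH_g$. For independent copies, $\|\xi\|_1\le\frac32\|\xi+\xi'\|_1$. Therefore
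\begin{equation}\label{eq:xi}
\|\xi_v\|_1\le C2^a(V_g+\eps U_k)+CH_g.
\end{equation}
The last term is absent when $\ell_g$ divides $\tau$. This bounds $\E\,e_k(0,v)^+$ for every fixed link.

Next we bound $\E R_k$. Let $R^*$ be the maximum of $R_g$ over the $O(4^a)$ relevant cells, so $\E R^*\le C4^{a/p}H_g\le C2^{-\chi a/2}U_k$. Let $x^*$ be a fixed substring of $X$, made of $O(2^a)$ blocks of length $\ell_g$, that contains all relevant letters. For each substring $x$ of $x^*$, subadditivity and~\eqref{eq:quasi} give
\[
\alpha_g(x)-\alpha(x)\le\alpha_g(x^*)-\alpha(x^*)+2R^*.
\]
By~\eqref{eq:D}, $\alpha_g(x^*)-\alpha(x^*)$ has mean at most $C2^a\eps U_k$. The same holds for $Y$. With~\eqref{eq:quasi}, this bounds all defects in $R_k$.

Given a slow $k$-link, move both ends inwards to corners of $g$-cells, using $O(1)$ slow $g$-links. For large $a$, Lemma~\ref{lem:cheap} applies between these corners. There are $O(16^a)$ pairs of corners, and we sum~\eqref{eq:xi} over them. Altogether, each variable $\Xi$ of Lemma~\ref{lem:crude} satisfies
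\[
\E\,\Xi\le C2^{5a}(V_g+\eps U_k)+C2^{-\chi a/2}U_k.
\]

Apply Lemma~\ref{lem:crude} with $j=k-a'$ and $\mathcal A=\{\Xi>U_k/20\}$. It gives
\[
\frac{\|\Xi\|_p}{U_k}\le\frac1{20}+C2^{-\chi a'/2}+C2^{Ca'}\Big(\frac{\E\,\Xi}{U_k}\Big)^{1/(2p)}.
\]
Choose $a'$ so that the second term is at most $1/20$. Then choose $a$, and then $C_*$, so that the third is at most $1/20$ whenever $V_g<U_k/C_*$ and $n$ is large. In that case $H_k\le1+(C\eps+3/10)U_k<U_k$, since $U_k\ge2^{\chi(k-1)}$ is large. Hence $U_k=2^\chi U_{k-1}$.
\end{proof}

It remains to exclude the second alternative. The idea is that $I_k$ is nearly additive and barely changes when one string is shifted against the other. Yet a long enough shift decorrelates its summands.

\begin{lemma}\label{lem:V}
Let $r=\log_2(M/s_i)$. If levels $i,\dots,i+r$ are inner, then $V_i=o(U_i)$, uniformly in $i$.
\end{lemma}
\begin{proof}
For $i<k\le i+r$, write $I_k=I_{k-1}+I'_{k-1}+E_k$, where $I'_{k-1}$ is the copy on the second half. The cost of forcing the path through the midpoint is nonnegative, and so are the two defects there. Each has mean at most $2D(\ell_{k-1})$. So $\|E_k\|_1\le C\eps U_k$, while $\|E_k\|_4\le CU_k$. Interpolation gives $\|E_k\|_2\le C\eps^{1/3}U_k$.

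Put $B=\max_{i\le k\le i+r}2^{-(k-i)/2}U_k$. Let $S_k$ be the sum of the $2^{k-i}$ consecutive copies of $I_i$ inside $I_k$. The errors at any one level are independent and centered, so
\begin{equation}\label{eq:add}
\|I_k-S_k\|_2\le Cr\eps^{1/3}2^{(k-i)/2}B.
\end{equation}
Our choice of $c$ ensures $r\eps^{1/3}=o(1)$. Thus $2^{-(k-i)/2}V_k\le CU_i+o(B)$ in this range. Also $V_k\le CU_i$ for $k\le i$. Since $\chi<1/2$, Lemma~\ref{lem:dich} now gives $B\le CU_i+o(B)$, so $B=O(U_i)$.

Take $k=i+r$, $k'=k-\frac12\log_2M$ and $u=(\ell_{k'},w_{k'})$. Go from $0$ to $u+(\ell_k,0)$ by the $k'$-link $u$ and the $k$-link $(\ell_k,0)$, in either order. The $k'$-links have $\|e_{k'}\|_1\le CH_{k'}\le C\eps U_k$. By~\eqref{eq:D} and~\eqref{eq:compare}, $I_k$ differs from its translate by $u$ by $O(\eps U_k)$ in $1$-norm. Hence the difference is $O(\eps^{1/3}U_k)$ in $2$-norm. If $S'_k$ is the translate of $S_k$, then~\eqref{eq:add} gives $\|S_k-S'_k\|_2=o(2^{r/2}U_i)$.

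The translation shifts $X$ by $\ell_{k'}-w_{k'}$ and $Y$ by $\ell_{k'}+w_{k'}$. These are different multiples of $\ell_i$, because $w_{k'}=\sqrt M\,\ell_i$. So the $2^{r+1}$ summands of $S_k$ and $S'_k$ belong to distinct pairs of an $X$-block and a $Y$-block. Each has mean zero given either of its blocks, so they are orthogonal. Therefore $\|S_k-S'_k\|_2=2^{(r+1)/2}V_i$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
By Lemmas~\ref{lem:dich} and~\ref{lem:V}, we have $U_k=2^\chi U_{k-1}$ at all but $O((\log n)^c)$ levels of each straight epoch. So only $o(\log n)$ levels are exceptional. At these levels, Lemma~\ref{lem:crude} gives $U_k\le C(s_{k-1}/s_k)^CU_{k-1}$. Both $s_1/s_J$ and $U_1=O(\ell_1)$ are $n^{o(1)}$. Hence $U_J\le n^{\chi+o(1)}$.

Choose $j$ with $\ell_j\le n/2<\ell_{j+1}$. Then $w_j=n^{1-o(1)}$. The edit graph of $X_n,Y_{n'}$ lies in a box of $n^{o(1)}$ $j$-cells, and its corners are joined by $n^{o(1)}$ $j$-links. Bound $\Delta-\alpha_j(X_n)-\alpha_j(Y_{n'})$ from above by~\eqref{eq:chain} and from below by Lemma~\ref{lem:save}. Then replace $\alpha_j$ by $\alpha$ using~\eqref{eq:hull}. Every error has $p$-norm at most $n^{o(1)}H_j$.
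\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
Fix $\chi<\min(\chi_0,1/10)$ and $p\ge\max(p_0,4/\chi)$. For large $n=AK^A$, the conclusions of Propositions~\ref{prop:lower} and~\ref{prop:upper} contradict each other. So $\delta(2^{-\lfloor(\log n)^c\rfloor})>n^{-2}$ for all such $n$.

Given a small $t$, take the least such $n$ with $2^{-\lfloor(\log n)^c\rfloor}\le t$. Then $\log n=O((\log(1/t))^{1/c})$. Since $\delta$ is nondecreasing on $[0,1]$, we get $\delta(t)>n^{-2}$, as required.
\end{proof}

\section{A streaming algorithm for random strings}

By Theorem~\ref{thm:curve}, there is $c>0$ such that $t=2^{-(\log n)^c}$ satisfies $\delta(t)\ge n^{-1/4}$ for large $n$. The algorithm is the banded dynamic program of~\cite{Ukk85} with $k=\lceil2tn\rceil$.

\medskip\hrule\smallskip
\noindent\textbf{Algorithm 1.} Input: $x,y\in\Sigma^n$.
\begin{enumerate}
\item Set $D_{0,0}=0$. Treat entries outside the matrix or with $|i-j|>k$ as $\infty$.
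\item For $i=0,\dots,n$, compute the other entries of row $i$ from left to right:
\[
D_{i,j}=\min\{D_{i-1,j}+1,\ D_{i,j-1}+1,\ D_{i-1,j-1}+\Delta(x_i,y_j)\}.
\]
\item Output $D_{n,n}$.
\end{enumerate}
\hrule

\paragraph{Correctness:} The output is the cost of a path, so it is at least $\Delta(x,y)$. Equality on random inputs follows from the next lemma.

\begin{lemma}
With probability $1-e^{-\Omega(\sqrt n)}$, every optimal path for $X_n,Y_n$ stays in the band $|i-j|\le k$.
\end{lemma}
\begin{proof}
Let $u$ be a vertex outside the band, with time $\tau\le n$ and offset $|d|\ge tn$. By~\eqref{eq:mean} and the convexity of $\delta$, the cheapest path through $u$ has expected cost at least
\[
2\gamma n+\tau\,\delta(|d|/\tau)\ge2\gamma n+n\,\delta(t)\ge2\gamma n+n^{3/4}.
\]
By (F2), the optimum has mean at most $2\gamma n+O(\sqrt{n\log n})$. By (F1), the two costs are equal with probability $e^{-\Omega(\sqrt n)}$. Take a union bound over $u$.
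\end{proof}

\paragraph{Complexity analysis:} There are $O(nk)$ entries, and each takes constant time. Row $i$ needs only the previous row, the letter $x_i$, and the letters $y_{i-k},\dots,y_{i+k}$. It can be computed once $i+k$ letters of both strings have arrived, so $O(k)$ words suffice. This proves Theorem~\ref{thm:main}. Keeping the whole band also yields an optimal alignment in the same time.

\section{Discussion and further improvements}\label{sec:disc}

The natural next goal is a bound $\delta(t)\ge t^C$, which would make Algorithm 1 truly subquadratic. Proposition~\ref{prop:lower} already has polynomial strength. Our loss comes from Lemma~\ref{lem:V}. It must follow the interaction through about $\log(1/t)$ consecutive straight levels, with total error $o(1)$, before a shift decorrelates it. This is what restricts $\log(1/t)$ to a small power of $\log n$. We have not tried to optimize the constant $c$.

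Algorithm 1 also does not certify its answer. It would be interesting to obtain the same expected running time with an algorithm that is correct on every input.

\end{document}
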